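\documentclass[reqno,11pt]{amsart}
\usepackage{amssymb}
\theoremstyle{plain}
\newtheorem{thm}[subsection]{Theorem}
\newtheorem{lem}[subsection]{Lemma}
\newtheorem{prop}[subsection]{Proposition}
\numberwithin{equation}{section}
\newcommand{\on}{\operatorname}
\newcommand{\Bun}{\on{Bun}}
\newcommand{\Loc}{\on{Loc}}
\newcommand{\Higgs}{\on{Higgs}}
\newcommand{\Op}{\on{Op}}
\newcommand{\Aut}{\on{Aut}}
\newcommand{\Hom}{\on{Hom}}
\newcommand{\Ext}{\on{Ext}}
\newcommand{\End}{\on{End}}
\newcommand{\Spec}{\on{Spec}}
\newcommand{\ad}{\on{ad}}
\newcommand{\el}{^{\mathrm{ell}}}
\newcommand{\tw}{^{(1)}}
\newcommand{\cG}{{\check G}}
\newcommand{\fg}{\mathfrak g}
\newcommand{\cg}{\check{\mathfrak g}}
\newcommand{\fb}{\mathfrak b}
\newcommand{\fn}{\mathfrak n}
\newcommand{\fz}{\mathfrak z}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
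\newcommand{\cF}{\mathcal F}
\newcommand{\cH}{\mathcal H}
\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cY}{\mathcal Y}
\newcommand{\bH}{\mathbf H}
\newcommand{\VV}{\mathbb V}
\newcommand{\PP}{\mathbb P}
\newcommand{\QQ}{\mathbb Q}

\begin{document}

\title[Geometric Langlands in prime characteristic]{Geometric Langlands
correspondence in prime characteristic beyond the generic locus:
the case of a simple group}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $G$ be a simple simply connected group with dual group $\cG$. Let $X$ be
a smooth projective curve of genus $>1$ over an algebraically closed field
whose characteristic $p$ exceeds a constant depending only on $G$. We
construct a family of crystalline $\cD$-modules on $\Bun_G$ parametrized by
the \emph{whole} stack $\Loc_\cG$ of flat $\cG$-bundles. It is maximal
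Cohen--Macaulay of rank one on the fiber product of the two Hitchin systems,
and it has the Hecke eigenvalue property. Thus every flat $\cG$-bundle,
whatever its $p$-curvature, is the eigenvalue of a non-zero Hecke
eigen-object. Over the locus of \emph{all irreducible} flat bundles the
family defines an equivalence of derived categories.

The main tools are a smooth atlas of $\Loc_\cG$ made of opers with simple
apparent singularities, and lattices in the Hecke eigensheaves of
characteristic $0$.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{The correspondence in characteristic $p$}
Let $X$ be a smooth projective curve of genus $g>1$ over an algebraically
closed field $k$. The geometric Langlands correspondence relates
$\cD$-modules on $\Bun_G$ to coherent sheaves on the stack $\Loc_\cG$ of
local systems, that is, of $\cG$-bundles with a connection. In characteristic
$0$ it is now a theorem \cite{GLC}.

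Its study for crystalline $\cD$-modules in characteristic $p$ began with
Bezrukavnikov and Braverman \cite{BB}. Here both sides live over the Hitchin
base $A$ of the Frobenius twist $X\tw$. For $GL(n)$ they obtained an
equivalence over the locus of smooth spectral curves. Groechenig \cite{Gr}
extended it to all irreducible local systems, using Arinkin's autoduality of
compactified Jacobians \cite{Ar1}. Chen and Zhu \cite{CZ2} treated semisimple
groups over the locus of smooth cameral curves. For the related duality of
Higgs bundles in type $A$ beyond integral spectral curves, see
\cite{Li,To}.

For a general group these works leave two problems open. The first is to
cross the discriminant in $A$, where the Hitchin fibers cease to be abelian
varieties. The second is the Hecke eigenvalue property: for lack of
intersection cohomology $\cD$-modules, Hecke functors were available only for
minuscule coweights (see \cite[\S5]{BB} and \cite[\S1.3]{CZ2}).

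\subsection{The results}
Let $G$ be simple and simply connected, and let $p$ be larger than a constant
which depends on $G$ but not on $X$ or $g$. Put $\Higgs=T^*\Bun_G\tw$. We
prove the following.

\smallskip
(a) There is a family $\cP$ of $\cD$-modules on $\Bun_G$, parametrized by all
of $\Loc_\cG$, which is maximal Cohen--Macaulay of rank one on
$\Loc_\cG\times_A\Higgs$ (Theorem \ref{T:main}).

(b) There is a crystalline Hecke functor attached to the quasi-minuscule
representation $V$ of $\cG$, which is faithful, and $\cP$ is an eigen-module
for it (Theorem \ref{T:hecke}). So every local system $\sigma$ has a non-zero
eigen-object $\Aut_\sigma$. This includes unstable local systems and those
with nilpotent or zero $p$-curvature.

(c) The kernel $\cP$ gives an equivalence between the derived category of
coherent sheaves on the stack of all irreducible local systems and that of
coherent modules over the corresponding localization of $\cD_{\Bun_G}$
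(Theorem \ref{T:equiv}).

\smallskip
The bound on $p$ is not made explicit. We do not construct Hecke functors for
all representations, and we do not compare our functor with that of
\cite{CZ2} on their common domain. We also do not prove full faithfulness at
reducible local systems. Some restriction in (c) is to be expected, since
eigen-objects with nilpotent $p$-curvature are not unique
(\S\ref{SS:nonunique}).

\subsection{Opers and lattices}
We make no use of the structure of singular Hitchin fibers. We start instead
from the construction of eigensheaves out of opers \cite{BD}, allowing
apparent singularities as in \cite{FG,GLC2}. The resulting $\cD$-modules are
induced from vector bundles, so they make sense over the Witt vectors and
their reductions are Cohen--Macaulay. The link between non-singular opers and
the duality in characteristic $p$ is due to Bezrukavnikov and Travkin
\cite{BT}.

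Two things have to be shown. First, opers with \emph{simple} apparent
singularities cover $\Loc_\cG$ smoothly. This confines us to finitely many
local situations, and it is the reason why the bound on $p$ is independent of
$X$. (In characteristic $0$, oper structures with unrestricted singularities
on irreducible local systems were constructed in \cite{Ar2}.) Second, the
modules on different charts glue. In characteristic $0$ this follows from
\cite{GLC}, on which our proof depends. It survives reduction modulo $p$
because the reductions are generically irreducible. Statement (c) is then
deduced from (a) and (b) by an argument modelled on \cite{Ar1} and \cite{Br}.

Section \ref{S:prelim} collects known facts. Section \ref{S:opers} produces
the atlas, and Section \ref{S:kernel} the module $\cP$. The Hecke property is
proved in Section \ref{S:hecke} and the equivalence in Section \ref{S:equiv}.

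\section{$\cD$-modules and the Hitchin fibrations}\label{S:prelim}

\subsection{Conventions}
From now on $G$ is simple and simply connected, of rank $r$ and Coxeter
number $h$; thus $\cG$ is adjoint. We write $\Bun=\Bun_G$, $\Loc=\Loc_\cG$
and $d=\dim\Bun$. Groups and representations are defined over
$\Lambda=\mathbb Z[1/N!]$. The integer $N$ depends only on the root system and
will be enlarged finitely many times. We always assume $p>N$.

\subsection{Crystalline $\cD$-modules}\label{SS:dmod}
A $\cD$-module on a smooth scheme, over any base, is a quasi-coherent sheaf
with a flat connection. On a smooth stack $Y$ it is a compatible system of
these on smooth schemes $S\to Y$.

Let $Y$ be defined over $k$, with $\dim T^*Y=2\dim Y$. Then $\cD_S$ is an
Azumaya algebra on $T^*S\tw$, and $\cD$-modules on $Y$ are twisted sheaves on
$T^*Y\tw$ (see \cite{BMR}, \cite[\S3]{BB}, \cite[Appendix B]{CZ2}). Supports,
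the Cohen--Macaulay property and derived categories are understood in this
sense. The \emph{rank} of a twisted sheaf is its rank over the center of
$\cD_S$, on its support, divided by $p^{\dim S}$.

For a smooth representable $f:Y'\to Y$, the inverse image $f^*$ and the de
Rham direct image $f_*$ are computed through the correspondence
$Y'\times_YT^*Y$. If $f$ is also proper, of relative dimension $n$, then $f_*$
is right adjoint and $f_*[2n]$ is left adjoint to $f^*$.

\subsection{The Hitchin maps}
We identify the Hitchin bases of $G$ and $\cG$ (the sign is fixed in
\S\ref{SS:weyl}). Let $\chi:\Higgs\to A$ be the Hitchin map. Let
$c:\Loc\to A$ be given by the invariant polynomials of the $p$-curvature.

Put $F=k(X)$ and $F'=k(X\tw)$. A point $a\in A$ is \emph{elliptic} if it is
regular semisimple over $F'$ and the associated $F'$-torus is anisotropic.
Elliptic points form an open set $A\el$, whose complement is the union of the
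images of the Hitchin bases of the proper Levi subgroups. Preimages of $A\el$
carry the same superscript.

\begin{thm}\label{T:known}
\begin{enumerate}
\item The maps $\chi$ and $c$ are flat of relative dimension $d=\dim A$, and
their sources are local complete intersections.
\item Over a dense open subset $A^0\subset A\el$, each fiber of $\chi$ is a
$Z(G)$-gerbe over an abelian variety, and each fiber of $c$ is a disjoint
union of $|Z(G)|$ abelian varieties.
\item $\Higgs\el$ and $\Loc\el$ are smooth symplectic Deligne--Mumford
stacks, proper over $A\el$, with stabilizers of order prime to $p$.
\end{enumerate}
\end{thm}

By \cite[Corollary 1.3]{CZ1}, $\Loc$ is isomorphic to the stack of Higgs
$\cG$-bundles \'etale locally on $A$. So these are standard facts about Higgs
bundles. Part (1) follows from the dimension of the global nilpotent cone
\cite[Appendix D]{AGKRRV}. For (2) see \cite[\S4]{Ng} and
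\cite[\S\S2--3]{CZ2}. For (3) see \cite[II.4]{Fa}, \cite[\S\S4.11, 6.1]{Ng}
and \cite[\S5]{HZ}; smoothness and the symplectic forms come from duality on
$X$.

We shall use that $\Loc$ is \emph{normal}. Indeed, a maximal parabolic $Q$
contributes to $A\setminus A\el$ a subset of codimension
$2(g-1)\dim(G/Q)-1$. This is at least $2$ unless $G=SL(2)$ and $g=2$. In that
case the general non-elliptic spectral curve is nodal, so the corresponding
fiber is generically smooth. Hence $\Loc$ is always smooth in codimension one.

A local system is \emph{irreducible} if it has no horizontal reduction to a
proper parabolic. The next lemma applies also to adjoint quotients of Levi
subgroups of $\cG$.

\begin{lem}\label{L:irr}
A local system $\sigma$ is irreducible if and only if $c(\sigma)$ is
elliptic. In that case any $\sigma'$ with $c(\sigma')=c(\sigma)$ is isomorphic
to $\sigma$ over $F$.
\end{lem}

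\begin{proof}
Work over $F$, and let $\psi$ be the $p$-curvature; it is horizontal. Suppose
that $\sigma$ is irreducible. A non-zero nilpotent part of $\psi$ would have a
horizontal Jacobson--Morozov parabolic, so $\psi$ is semisimple. The
connection on its centralizer has zero $p$-curvature. By Cartier descent the
centralizer comes from a connected reductive $F'$-group of horizontal
automorphisms. This group contains no $\mathbb G_m$, and it is quasi-split
because $F'$ is a $C_1$ field. So it is an anisotropic torus. Conversely, if a
regular semisimple $\psi$ lies in a proper parabolic subalgebra, then its
centralizer is isotropic.

In the same way, the isomorphisms of bundles taking $\psi$ to $\psi'$ descend
to a torsor under an $F'$-torus. This torsor is trivial, and its points are
horizontal isomorphisms.
\end{proof}

\section{Opers with simple apparent singularities}\label{S:opers}

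\subsection{Oper structures}
Let $\cg=\bigoplus\cg_j$ be the grading by height, and put
$\fb=\cg_{\ge0}$, $\fn=\cg_{>0}$, $\fn^-=\cg_{<0}$. Let $f_1,\dots,f_r$ be the
root vectors in $\cg_{-1}$ and $f_0=\sum f_i$. The tangent bundle $T$ of the
flag variety $\cB$ of $\cG$ has a subbundle $\cE$ corresponding to
$\cg_{-1}$. It is a sum of $r$ line bundles.

An \emph{oper structure} on $\sigma$ is a section $s$ of the associated bundle
of flag varieties such that $\nabla s\in s^*\cE\otimes\Omega_X$ and none of
the components $\phi_1,\dots,\phi_r$ of $\nabla s$ vanishes identically. Let
$m_x$ be the order of $\Pi=\prod\phi_i$ at $x$. We call $s$ \emph{simple} if
$m_x\le1$ for all $x$. The deformations of $s$ are governed by the complex
$$
N_s=[\,s^*T\longrightarrow s^*(T/\cE)\otimes\Omega_X\,]
$$
in degrees $0,1$: the tangent space is $H^0(X,N_s)$ and the obstructions lie
in $H^1(X,N_s)$.

\begin{thm}\label{T:atlas}
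Let $\sigma\in\Loc(k)$ and $y\in X(k)$. Then $\sigma$ has a simple oper
structure $s$ with $m_y=0$ and $H^1(X,N_s)=0$.
\end{thm}

The proof occupies the rest of this section.

\subsection{A local estimate}
The differential of $N_s$ is $\cO_{X\tw}$-linear. Let $\cN_s$ and $\cC_s$ be
its kernel and cokernel, viewed as coherent sheaves on $X\tw$. Let
$\cO=k[[t]]$ be the completed local ring at $x$. In a trivialization adapted
to $s$ we have $\nabla=d+(f+\beta)dt$, with $f=\sum\phi_if_i$ and
$\beta\in\fb[[t]]$. The differential is the connection
$$
\Delta\eta=\eta'+[f+\beta,\eta]\bmod\fb,\qquad\eta\in\fn^-[[t]],
$$
followed by the projection to $\fn^-/\cg_{-1}$. For $\eta$ in the kernel,
$\Delta\eta$ is the variation of $f$. So $\eta$ preserves the divisors of the
$\phi_i$ near $x$ exactly when $\Delta\eta$ lies in
$\Sigma=\bigoplus\cO\phi_if_i$. Let $e_x$ be the colength in $\cN_s$ of the
subsheaf defined by this condition, and $\kappa_x$ the length of $\cC_s$ at
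$x$.

\begin{lem}\label{L:estimate}
All $\kappa_x$ are finite. If $m_x\le2hr$, then $\kappa_x=0$ and $e_x=m_x$.
If $m_x\ge2$, then $e_x\ge\kappa_x+2$.
\end{lem}

\begin{proof}
Put $\kappa'=\dim\fn^-[[t]]/(\on{im}\Delta+\Sigma)$. From the definitions,
$\kappa_x\le\kappa'$ and $e_x-\kappa_x=m_x-\kappa'$. As $p$ is large, it
suffices to show that $\kappa'\le Cm_x/p$ with $C$ depending only on $G$.

Let $I$ be the smallest $\Delta$-stable $\cO$-submodule containing $\Sigma$.
Integration by parts gives $I\subset\on{im}\Delta+\Sigma$. So $\kappa'$ is the
dimension of the cokernel of $\Delta$ on $J=\fn^-[[t]]/I$.

The element $f$ is conjugate to $f_0$ under the torus over $k((t))$, and
$[f_0,\cg_{-j}]=\cg_{-j-1}$. Hence
$[f,\cg_{-j}[[t]]]\supset\Pi^h\cg_{-j-1}[[t]]$. Suppose that $I$ contains
$\Pi^a\cg_{-i}[[t]]$ for all $i\le j$. Applying $\Delta$ to
$\Pi^{a+1}\cg_{-j}[[t]]$ shows that it contains
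$\Pi^{a+1+h}\cg_{-j-1}[[t]]$. Thus $\Pi^{h(h+1)}$ kills $J$, and
$\dim J\le Cm_x$.

By Cartier's theorem the map $\cO\otimes_{k[[t^p]]}\ker(\Delta|_J)\to J$ is
injective. Therefore $\kappa'=\dim\ker(\Delta|_J)\le\dim J/p$.
\end{proof}

\subsection{Rational curves of jets}
Consider the Weil restriction along $X\to X\tw$ of the bundle of flag
varieties. Let $\cY\to X\tw$ be its closed subscheme defined by
$\nabla s\in\cE\otimes\Omega_X$. Oper structures are sections of $\cY$. Points
of a fiber $\cY_x$ are jets, defined over $R=k[t]/t^p$.

Let $\cY^0\subset\cY$ be the open set where the linearized equation
$R\otimes\fn^-\to R\otimes(\fn^-/\cg_{-1})$ is surjective. It is smooth over
$X\tw$ of relative dimension $pr$, and its relative tangent space is the kernel
of that map. By Lemma \ref{L:estimate} it contains every jet for which all
$\phi_i$ have order at most $2h$. Recall that a rational curve in a smooth
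variety is \emph{very free} if the tangent bundle is ample on it.

\begin{lem}\label{L:teeth}
If $m_x=0$, there is a very free rational curve in $\cY^0_x$ through the jet of
$s$.
\end{lem}

\begin{proof}
We may take $f=f_0$. Rescaling $t$ and conjugating by the principal cocharacter
gives a family over $\mathbb A^1$. Its members away from $0$ are isomorphic to
the given situation, and its member at $0$ has $\beta=0$. Pointed very free
curves deform in smooth families, so we may assume $\beta=0$.

The connection is then trivial. The jet is the composite of an embedding
$\Spec R\to\PP^1$ with the orbit $\iota:\PP^1\to\cB$ of the principal
$SL(2)$. Any two such jets through the same point differ by an automorphism of
$R$. The bundle $\iota^*T$ has a filtration with quotients
$\cO(2j)\otimes\cg_{-j}$, $j\ge1$.

Identify $\mathfrak{sl}_2=H^0(\PP^1,\cO(2))$ with polynomials of degree $\le2$
in a coordinate $w$, and put
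$$
u=t+t^hw+t^{2h-1}w^2 .
$$
For $\epsilon\in k^\times$ define $\gamma\in SL_2(R)$ by $\gamma(0)=1$ and
$\xi:=\gamma^{-1}\gamma'\equiv\epsilon\,\partial_tu\bmod t^{p-1}$. Then
$\xi=\epsilon\,\partial_tu+O(\epsilon^2)$. Consider the curve of jets
$w\mapsto\iota(\gamma w)$. Along it every $\phi_i$ is the value of $\xi$ at
$w$. This is a unit for $w\ne\infty$ and has order $2h-2$ at $w=\infty$. So the
curve lies in $\cY_x^0$, and at $w=0$ it passes through a jet of the required
kind.

After the gauge transformation $\gamma$, the linearized equation becomes an
operator $\partial_t+A_\xi:R\otimes\iota^*T\to R\otimes\iota^*(T/\cE)$. Here
$A_\xi$ is linear in $\xi$, raises the filtration by at most one, and has
leading part $\xi\ad f_0$. The kernel is ample if and only if the operator is
surjective on $H^0$ after twisting by $\cO(-2)$.

Put $U_j=H^0(\cO(2j-2))\otimes\cg_{-j}$ and split the filtration, so that
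$H^0(\iota^*T(-2))=U:=\bigoplus U_j$. Rescale $U_j$ by $\epsilon^{j}$ and let
$\epsilon\to0$. Surjectivity is an open condition, so it is enough to prove
that
$$
\partial_t+\partial_tu\cdot\ad f_0:\ R\otimes U\longrightarrow R\otimes(U/U_1)
$$
is surjective.

As an endomorphism of $R\otimes U$ this operator equals
$e^{-u\ad f_0}\partial_te^{u\ad f_0}$. Its cokernel is identified with $U$ by
sending $\eta$ to the coefficient of $t^{p-1}$ in $e^{u\ad f_0}\eta$. So we need
the coefficients in $t$ of the elements $e^{u\ad f_0}v$, $v\in\cg_{-1}$, to
span $U$. Now $u^j$ is a combination, with non-zero coefficients, of the
monomials $t^{j+(h-1)a}w^a$ with $0\le a\le2j$. For $0\le j\le h-2$ these
powers of $t$ are pairwise distinct. Since
$(\ad f_0)^j\cg_{-1}=\cg_{-1-j}$, we are done.
\end{proof}

Put $\kappa(s)=\sum\kappa_x$. Say that $s$ is \emph{$n$-free} if
$H^1(\cN_s(-D))=0$ for all effective divisors $D$ on $X\tw$ of degree $\le n$.
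In that case a subsheaf $\cN'\subset\cN_s$ of colength $e$ satisfies
\begin{equation}\label{E:drop}
h^0(\cN')\le h^0(\cN_s)-\min(e,n).
\end{equation}

\begin{lem}\label{L:comb}
Let $s$ be an oper structure on $\sigma$. For every $n$ there is an $n$-free
oper structure $s'$ on $\sigma$ with $\kappa(s')\le\kappa(s)$.
\end{lem}

\begin{proof}
We smooth a comb as in \cite[\S2]{GHS} and \cite{dJS}. By N\'eron's smoothening
process \cite[Ch.~3]{BLR}, finitely many blow-ups at points of $s$ above zeros
of $\Pi$ put $s$ in the smooth locus $\cY'$ of a modification of $\cY$. Attach
to $s$, at many general points, curves given by Lemma \ref{L:teeth}. After
taking multiple covers and deforming, we may assume that they are embedded and
have general tangent directions.

The normal bundle of the comb is ample on the teeth. On $s$ it arises from the
normal bundle of $s$ by as many general positive elementary transformations as
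there are teeth. With enough teeth it is therefore globally generated, and its
twist by $\cO(-D)$ has no $H^1$ for $\deg D\le n$. A general deformation of the
comb is then a section $s'$ of $\cY'$ whose normal bundle has the same
vanishing property. It is an oper structure, and its normal bundle is a
subsheaf of finite colength in $\cN_{s'}$. So $s'$ is $n$-free.

The cokernel of the linearized equation is a coherent sheaf on $\cY$ which
vanishes along the teeth. Semicontinuity of its length gives
$\kappa(s')\le\kappa(s)$.
\end{proof}

\begin{prop}\label{P:simple}
Theorem \ref{T:atlas} holds for every $\sigma$ that has some oper structure.
\end{prop}

\begin{proof}
Let $\kappa$ be the invariant of one oper structure. Choose a
$(3\kappa+2)$-free $s'$ with $\kappa(s')\le\kappa$. Let $Z$ be an irreducible
component through $s'$ of the scheme of oper structures on $\sigma$, and let
$s\in Z$ be general. Then $\kappa(s)\le\kappa$. Along a trait joining the
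generic point of $Z$ to $s'$, the sheaves $\cN$ specialize to a subsheaf of
$\cN_{s'}$ of colength at most $\kappa$. So $s$ is $(2\kappa+2)$-free. In
particular $h^1(N_s)=\kappa(s)$, and
$$
\dim Z\ge h^0(\cN_s)-\kappa(s).
$$

Suppose that $\Pi$ has a multiple zero. Let $S$ consist of one such zero
together with all $x$ such that $\kappa_x>0$. Every point of $S$ is a multiple
zero, and $|S|\le\kappa+1$. Near $s$ the pattern of multiplicities of the
$\phi_i$ is constant on $Z$. Hence keeping the zeros in $S$ at their places
defines a reduced subscheme of codimension at most $|S|$. Its tangent space
consists of sections of a subsheaf of $\cN_s$ of colength $\sum_Se_x$. By
\eqref{E:drop},
$$
\min\Big(\sum_{x\in S}e_x,\ 2\kappa+2\Big)\le|S|+\kappa(s).
$$
This is impossible: the right side is at most $2\kappa+1$, while
$\sum_Se_x\ge\kappa(s)+2|S|$ by Lemma \ref{L:estimate}.

So $s$ is simple. Then $\cC_s=0$ and $H^1(X,N_s)=0$, so $Z$ is smooth at $s$
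with tangent space $H^0(\cN_s)$. If all general members of $Z$ had a zero at
$y$, all these sections would lie in a subsheaf of colength $e_y=1$. This
contradicts \eqref{E:drop}.
\end{proof}

\subsection{Proof of Theorem \ref{T:atlas}}
The conclusion of the theorem is an open condition on $\sigma$. Choose a minimal
horizontal parabolic reduction of $\sigma$, with Levi quotient $L$. Then
$\sigma$ degenerates to the local system induced from an irreducible $L$-local
system. We may assume that $\sigma$ is of this form. By Proposition
\ref{P:simple} and the properness of $\cB$, it is enough to find an oper
structure over $F$.

The map $c$ is surjective on non-singular $L_{\ad}$-opers on $X$, since its
leading term is the Frobenius of the Hitchin base \cite[Appendix]{BT}. By Lemma
\ref{L:irr} we may therefore write $\nabla=d+\omega\,dt$ over $F$, where
$$
\omega\in\on{Lie}(L)\otimes F,\qquad
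\omega\equiv\sum_{i\in I}\phi_if_i\bmod\fb,\qquad\phi_i\ne0,
$$
and $I$ is the set of simple roots of $L$. We show that a further simple root
$j$ can be added to $I$. The theorem then follows by induction.

For $1\le l\le6$, let $\fn_l$ be the span of the root vectors of the Levi
subalgebra of $I\cup\{j\}$ in which $\alpha_j$ has coefficient $-l$. Choose an
$F'$-linear complement $C_l$ to the image of $\nabla$ on $\fn_l\otimes F$. By
Cartier's theorem $\dim_{F'}C_l\le\dim\fn_l$. For $\phi\in F$, successive gauge
transformations from $\exp(\fn_l\otimes F)$ bring $\omega+\phi f_j$ to the form
$\omega+\sum_l\omega_l(\phi)$. Here $\omega_l:F\to C_l$ is a homogeneous
polynomial map of degree $l$ over $F'$.

The equations $\omega_l(\phi)=0$ involve $[F:F']=p$ variables, and the sum of
their degrees is at most $6\dim G<p$. By the Tsen--Lang theorem \cite{La} they
have a solution $\phi\ne0$. Then $\omega$ is gauge equivalent to
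$\omega+\phi f_j$, as required. \qed

\section{The universal $\cD$-module}\label{S:kernel}

The main result of this section is the following.

\begin{thm}\label{T:main}
There is a coherent $\cO_{\Loc}\boxtimes\cD_{\Bun}$-module $\cP$ which is a
maximal Cohen--Macaulay twisted sheaf of rank one on $\Loc\times_A\Higgs$. Its
pull-back to each chart of \S\ref{SS:charts} is the localization $M_k$ of a
tensor product of Weyl modules at the critical level.
\end{thm}

\subsection{Lifting to characteristic $0$}
Let $W$ be the ring of Witt vectors of $k$. Let $K$ be an algebraic closure of
its fraction field and $\overline W\subset K$ the valuation ring. Fix a
homomorphism $\QQ\to K^\times$, $a\mapsto p^a$, and a lifting of $X$ to $W$.
The stack $\Loc_W$ is flat along its special fiber, because this fiber has the
expected dimension.

We test $\cD$-modules on affine open subschemes $S$, with $S_k\ne\emptyset$, of
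the stacks of $G$-bundles trivialized to a finite order at a fixed point. They
are smooth over $\Bun_W$, have irreducible fibers over $W$, and cover $\Bun$.
Let $S^0\subset S$ be the open set of bundles with no non-zero nilpotent Higgs
field. It meets $S_k$ by Theorem \ref{T:known}(1). Over $S^0$ the Hitchin map is
finite and flat on each cotangent space; let $n_0$ be its degree.

\subsection{Schemes of opers}
Let $\lambda$ be zero or a fundamental weight of $G$, regarded as a coweight of
$\cG$. Put $f_\lambda=\sum t^{\langle\lambda,\alpha_i\rangle}f_i$. Let
$\Op^\lambda$ be the $\Lambda$-scheme of connections $d+(f_\lambda+\beta)dt$,
$\beta\in\fb[[t]]$, modulo $\exp\fn[[t]]$. An oper on the punctured disc has a
Drinfeld--Sokolov canonical form, given by $r$ Laurent series. We refer to
their coefficients as the \emph{coefficients} of the oper.

\begin{lem}\label{L:coeff}
The coefficients generate the $\Lambda$-algebra $\cO(\Op^\lambda)$.
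\end{lem}

\begin{proof}
Give $t^m\cg_\alpha$ the weight $m+\langle\lambda+\rho,\alpha\rangle$, where
$\alpha$ is a root or zero. Then $\nabla_0=\partial_t+\ad f_\lambda$ is
homogeneous, and $\fb[[t]]dt$ has positive weights. In all large weights
$\fn[[t]]$ and $\fb[[t]]$ coincide with $\fn((t))$ and $\fb((t))$. So, after
enlarging $N$, the map $\ad f_\lambda:\fn[[t]]\to\fb[[t]]$ is split injective.
The usual reduction by height then identifies $\Op^\lambda$ with a graded
complement to its image.

By the graded Nakayama lemma it suffices to see that the tangent map
$$
\fb[[t]]/\nabla_0\fn[[t]]\longrightarrow\fb((t))/\nabla_0\fn((t))
$$
is split injective in each weight. It is bijective in large weights. It is
injective over $\QQ$, where $\nabla_0$ increases the order of a pole. Enlarging
$N$ takes care of the finitely many remaining weights.
\end{proof}

Let $\theta=(\lambda_1,\dots,\lambda_m)$, $m\ge1$, be a list of such weights.
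Let $B\subset X_W^m$ be the scheme of distinct points $b=(x_1,\dots,x_m)$. Let
$\Op^\theta\to B$ classify pairs $(\sigma,s)$ for which $\phi_i$ has divisor
$\sum_j\langle\lambda_j,\alpha_i\rangle x_j$. Such a pair is an oper on
$X\setminus b$ whose restriction near $x_j$ lies in $\Op^{\lambda_j}$. By Lemma
\ref{L:coeff}, $\Op^\theta$ is affine over $B$, and locally on $B$ its ring of
functions is generated by the coefficients at the $x_j$.

\subsection{Weyl modules}\label{SS:weyl}
Let $\widehat\fg$ be the affine algebra of $G$ at the critical level. Let
$\VV^\lambda$ be the $\widehat\fg$-module induced from the Weyl module
$V^\lambda$, and put $\VV=\VV^0$. Over $\QQ$ the Feigin--Frenkel theorem
\cite{Fr} identifies the center $\fz$ of the vertex algebra $\VV$ with
$\cO(\Op^0)$. We identify the Hitchin bases of $G$ and $\cG$ by the symbol of
this isomorphism. The coefficients of opers act on $\VV^\lambda$ as the Fourier
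modes of $r$ generators of $\fz$. We choose $N$ so that these generators are
defined over $\Lambda$; then all their modes are too.

Let $M$ be the family over $B$ of localizations on $\Bun_W$ of
$\bigotimes\VV^{\lambda_j}_{x_j}$. It is the critically twisted $\cD$-module
induced from the vector bundle $\bigotimes V^{\lambda_j}_{x_j}$. We remove the
twist using the square root of the canonical bundle of $\Bun_W$.

By Theorem \ref{T:known}(1) and its analogue in characteristic $0$, the
equations of $S\times_{\Bun}T^*\Bun$ in $T^*S$ form a regular sequence. So $M$
has a filtration for which $\on{gr}M$ is the pull-back to $B\times T^*\Bun_W$
of that vector bundle, up to the twist. Hence $M$ is flat over $B$ and
torsion-free over $\cO_S$. Moreover $M_k$ is maximal Cohen--Macaulay on
$B_k\times\Higgs$, because $\on{gr}M_k$ is.

Here is what we need from characteristic $0$.

\begin{thm}[\cite{GLC,GLC2,FG}]\label{T:glc}
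There is an object $\cP_K$ in the derived category of
$\cO_{\Loc_K}\boxtimes\cD_{\Bun_K}$-modules with the following properties.
\begin{enumerate}
\item Its fiber at every point of $\Loc_K$ is non-zero.
\item It is a Hecke eigensheaf whose eigenvalue is the universal local system.
\item The coefficients at the $x_j$, and at any further point where $\VV$ is
inserted, define an action of $\cO_{\Op^\theta_K}$ on $M_K$. With this action
$M_K$ is the derived pull-back of $\cP_K$ to $\Op^\theta_K$, up to a line
bundle on $B_K$.
\end{enumerate}
\end{thm}

Let us explain how this follows from the cited papers. Let $\mathbb L$ be the
Langlands equivalence. Take for $\cP_K$, up to a shift, the kernel of the
restriction of $\mathbb L^{-1}$ to $\on{QCoh}(\Loc_K)$. Properties (1) and (2)
are immediate.

By \cite[Theorem 18.5.2]{GLC2}, $\mathbb L$ takes the localization of a module
to the object obtained from its Drinfeld--Sokolov reduction by pulling back to
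global opers and pushing forward to $\Loc_K$. This holds up to a fixed shift,
and with moving points. By \cite{FG} the reduction of $\VV^\lambda$ is free of
rank one over $\cO(\Op^\lambda)$. Thus $\mathbb L(M_K)$ is, up to a line bundle
on $B_K$, the direct image of $\cO$ under $\Op^\theta_K\to\Loc_K\times B_K$,
compatibly with the coefficients. (There is no derived structure on
$\Op_K^\theta$, as $M_K$ has no negative self-extensions.) Since $\Op^\theta$ is
affine over $B$, applying $\mathbb L^{-1}$ gives (3).

We shall also use two standard facts. The connected components of $\Loc_K$ are
irreducible and are indexed by $\pi_1(\cG)$ \cite[2.11.4]{BD}. Since $g>1$, the
monodromy is Zariski dense outside a countable union of nowhere dense closed
substacks.

\begin{prop}\label{P:integral}
The action of $\cO_{\Op^\theta}$ preserves $M\subset M_K$, and $M$ is a coherent
$\cO$-module on $\Op^\theta\times S^0$. The reduction $M_k$ is supported
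scheme-theoretically on $\Op^\theta_k\times_A\Higgs$.
\end{prop}

\begin{proof}
The first claim follows from Lemma \ref{L:coeff}. The symbols of the
coefficients at a point $y\notin b$ are the Hitchin Hamiltonians. Over $S^0$ the
module $\on{gr}M$ is finite over them, which gives the second claim.

For the third, let $P\in\on{Sym}(\fg)^G$ be a basic invariant. The elements
$\zeta(v)=(vt^{-1})^p-v^{[p]}t^{-p}$, $v\in\fg_k$, are central in the enveloping
algebra of $\widehat\fg_k$. Substituting them in $P$ gives a
$G[[t]]$-invariant vector $v_P\in\VV_k$. Such invariants lie in $\fz_k$
\cite{ATV}, so $v_P$ is a function on $\Op^0_k$. Let us compute it.

The affine Harish-Chandra projection is injective on $\fz_k$, being the
Chevalley restriction on symbols. It is the pull-back along the Miura map
$\beta\mapsto d+(f_0+\beta)dt$, $\beta\in\cg_0[[t]]$. Indeed, this is an
identity on the $r$ generators, and it holds over $\QQ$ \cite[Ch.~8]{Fr}. The
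projection of $v_P$ is the value of $P$ on
$(\beta^{[p]}+\partial_t^{p-1}\beta)(0)$. The $p$-curvature $\psi$ of
$d+(f_0+\beta)dt$ is triangular with diagonal part
$\beta^{[p]}+\partial_t^{p-1}\beta$. So $v_P$ is the function $P(\psi(0))$.

Now insert $\VV$ at $y\notin b$. The algebra $\widehat\fg$ acts on the critical
line bundle over the scheme of bundles trivialized on the disc at $y$. This
action is the derivative of a group action, so it is restricted. Hence
$\zeta(v)$ acts as the central function given by the Frobenius twist of the
symbol of $vt^{-1}$. Therefore $P(\psi(y))$ acts on $M_k$ as the value of $P$ on
the Higgs field at $y$. These functions generate $\cO(A)$.
\end{proof}

\subsection{Charts}\label{SS:charts}
A \emph{chart} is an affine open subscheme $O\subset\Op^\theta$, where all
$\lambda_j\ne0$, which is smooth over $\Loc_W$ and over which the line bundle in
Theorem \ref{T:glc}(3) has been trivialized. That line bundle extends to the
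regular scheme $B_{W'}$ for a finite extension $W'$ of $W$, so the last
condition can be met near any point of $B_k$.

A simple oper structure with $H^1(X,N_s)=0$ is a point at which
$\Op^\theta\to\Loc_W$ is smooth. By Theorem \ref{T:atlas}, the special fibers of
the charts cover $\Loc$.

\begin{prop}\label{P:rank}
For every chart $O$, the twisted sheaf $M_k$ is maximal Cohen--Macaulay of rank
one on $O_k\times_A\Higgs$.
\end{prop}

\begin{proof}
By Riemann--Roch, $N_s$ has Euler characteristic $m-d$. So $O_k\times_A\Higgs$
has dimension $m+2d=\dim(B_k\times\Higgs)$, and $M_k$ is maximal
Cohen--Macaulay on it by \S\ref{SS:weyl}. By Theorem \ref{T:known}, its
irreducible components correspond to those of $O_k$. Let $\nu$ be the rank of
$M_k$ on one of them.

At the corresponding generic point of $O_k\times S_k$, the module $M$ is finite
and flat over a discrete valuation ring. Modulo $p$ its rank is $\nu n_0$. Hence
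$\nu n_0$ is the generic $\cO$-rank $\rho(C)$ of $\cP_K$ on $C\times S_K$, for a
component $C$ of $\Loc_K$. This number is positive, by Theorem \ref{T:glc}(1)
and because $M$ is torsion-free over $\cO_S$. It remains to show that
$\rho(C)\le n_0$.

Choose $\lambda$, zero or minuscule, so that opers with a single singular point
of type $\lambda$ lie over $C$. Fix this point $x\in X(W)$, and write $\Op_x$ and
$M_x$ for the fibers. Let $\mathcal A\subset\cO(\Op_x)$ be generated by $d$
coefficients at another point whose symbols are coordinates on the Hitchin base.
Then $M_x$ is finite over $\mathcal A\otimes\cO_{S^0}$. Over the function field of
$S_K$ it is a free $\mathcal A$-module of rank $n_0\dim V^\lambda$.

One coefficient at $x$ acts as a non-zero multiple of the Sugawara operator
$L_{-1}$. Its symbol is the value of the Higgs field at $x$, acting on
$V^\lambda$. As the weights of $V^\lambda$ are simple, this symbol has
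generically $\dim V^\lambda$ distinct eigenvalues, and the operator has at least
as many. So above a general $\overline W$-point of $\Spec\mathcal A$ the support of
$M_x$ contains at least $\dim V^\lambda$ points of $\Op_x(K)$. By finiteness they
extend to $\overline W$-points. At one of them, say $o$, the fiber of $M_x$ has
generic rank at most $n_0$.

The underlying $\overline W$-point $\sigma$ of $\Loc_W$ lifts to a point $o'$ of
a chart. By Theorem \ref{T:glc}(3), the fibers of $M_K$ at $o$ and $o'$ both
equal $H^0$ of the fiber of $\cP_K$ at $\sigma$. Semicontinuity on the chart
gives $\rho(C)\le n_0$.
\end{proof}

\subsection{Proof of Theorem \ref{T:main}}\label{SS:descent}
Let $O_1,O_2$ be charts. Let $T$ be an open subset of $O_1\times_{\Loc_W}O_2$
with irreducible special fiber. Such subsets cover the special fiber, because
$\Loc$ is normal. Let $M_1,M_2$ be the two pull-backs of the modules $M$ to $T$,
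with scalars extended to $\overline W$. Theorem \ref{T:glc}(3) gives an
isomorphism $\gamma:M_{1,K}\to M_{2,K}$, and these isomorphisms satisfy the
cocycle condition. We claim that $p^a\gamma$ is an isomorphism $M_1\to M_2$ for a
unique $a\in\QQ$.

Let $\xi$ be the generic point of $T_k\times S_k$. The stalks $M_{i,\xi}$ are
free of finite rank over a valuation ring with value group $\QQ$. Their
reductions are irreducible as connections along $S$, and remain so after any
extension of $k(T_k)$. Indeed, the generic Hitchin fiber is geometrically
integral, as is its pull-back to $S$. So by Proposition \ref{P:rank} each
reduction is a module of rank one over an Azumaya algebra over a field.

Choose $a$ so that $p^a\gamma$ maps $M_{1,\xi}$ into $M_{2,\xi}$ with non-zero
reduction. By irreducibility it is an isomorphism of these stalks. The reduction
of $M_i$ is maximal Cohen--Macaulay, so it embeds in its stalk at $\xi$. It
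follows that
\begin{equation}\label{E:lattice}
\text{a section of $M_{i,K}$ lies in $M_i$ if its germ lies in $M_{i,\xi}$.}
\end{equation}
Hence $p^a\gamma$ and its inverse are integral on all of $T\times S$. The number
$a$ is independent of $S$, since $\Bun$ is irreducible. This proves the claim.

On triple overlaps the maps $p^a\gamma$ satisfy the cocycle condition up to a
factor $p^{a'}$. As all of them are isomorphisms of lattices, $a'=0$. So their
reductions form a descent datum for the modules $M_k$. Let $\cP$ be the descended
module. It has the required properties by Propositions \ref{P:integral} and
\ref{P:rank}. \qed

\section{The Hecke eigenvalue property}\label{S:hecke}

\subsection{The Hecke functor}\label{SS:functor}
Let $\mu$ be the dominant short coroot of $G$, and $V$ the representation of
$\cG$ with highest weight $\mu$. It is faithful and self-dual, and $\cg$ is a
direct summand of $\End V$. The Schubert variety of $\mu$ in the affine
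Grassmannian has one singular point. Its blow-up $Z$ at that point is smooth and
projective, and the exceptional divisor $Z_0$ is a partial flag variety
\cite{NP}. Put $n=\dim Z$.

Let $\cH$ be the blow-up of the corresponding Hecke stack along the locus of
trivial modifications. The two projections $q_1,q_2:\cH\to\Bun\times X$ are smooth
and proper with fiber $Z$, and an involution of $\cH$ exchanges them. Over $W$ or
$k$, put
$$
\bH_Z(\cF)=q_{2*}q_1^*(\cF\boxtimes\cO_X)[n].
$$
This functor is self-adjoint relative to $X$.

On the exceptional divisor $q_1=q_2$, and the relative de Rham cohomology of this
divisor is trivialized by Chern classes. So the Gysin map and restriction give
natural maps
$$
(\cF\boxtimes\cO_X)\otimes H^*(Z_0)[n-2]\longrightarrow\bH_Z(\cF)\longrightarrow
(\cF\boxtimes\cO_X)\otimes H^*(Z_0)[n].
$$
The composite is the product with the first Chern class of the normal bundle. Let
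$U\subset H^*(Z_0)[n-2]$ be a graded complement to the kernel of this product on
the fiber. After enlarging $N$, it maps isomorphically onto a direct summand of
$H^*(Z_0)[n]$. We obtain a natural splitting
\begin{equation}\label{E:split}
\bH_Z(\cF)=\bH(\cF)\oplus(\cF\boxtimes\cO_X)\otimes U,
\end{equation}
which defines the functor $\bH$. In characteristic $0$, by the decomposition
theorem, we have removed exactly the summands supported at the singular point. So
there $\bH$ is the usual Hecke functor of $V$.

Let $\mathcal V$ be the bundle on $\Loc\times X$ associated with $V$, with its
connection along $X$. We write $V_\sigma$ for its restriction to $\sigma\times X$.

\begin{thm}\label{T:hecke}
There is an isomorphism $\bH(\cP)\simeq\cP\otimes\mathcal V$ of complexes of
$\cO_{\Loc}\boxtimes\cD_{\Bun\times X}$-modules.
\end{thm}

\subsection{The local computation}
For $z\in Z$ consider the vacuum module induced from $\on{Ad}_z\fg[[t]]$. After
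twisting by the critical line bundle, these modules form a $\cD$-module on $Z$
with a commuting action of $\widehat\fg$. Let $E$ be its de Rham cohomology
complex, shifted by $n$. It is a complex of $\widehat\fg$-modules over $\Lambda$.

Over $\QQ$, Beilinson and Drinfeld \cite[5.4.8, 5.4.10]{BD} show that the
convolution of $\VV$ with the intersection cohomology module of $\mu$ is
$\VV\otimes_\fz V_\fz$. Here $V_\fz$ is the fiber at the origin of the universal
oper in the representation $V$. The canonical form makes $V_\fz$ a free
$\fz$-module defined over $\Lambda$. Thus
\begin{equation}\label{E:BD}
H^*(E)\simeq(\VV\otimes_\fz V_\fz)\oplus(\VV\otimes U)
\end{equation}
over $\QQ$.

\begin{lem}\label{L:local}
After enlarging $N$, \eqref{E:BD} is an isomorphism over $\Lambda$.
\end{lem}

\begin{proof}
Let $\fg_-=t^{-1}\fg[t^{-1}]$. We first show that $E$ is a perfect complex over
the enveloping algebra $\mathcal U(\fg_-)$. For the PBW filtration, $\on{gr}E$ is
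the cohomology on $Z$ of the Koszul complex of the map
$T_zZ\to\fg((t))/\on{Ad}_z\fg[[t]]$. For large $l$, this Koszul complex comes by
extension of scalars from a bounded coherent complex over
$\cO_Z\otimes\on{Sym}(t^{-l}\fg[[t]]/t^l\fg[[t]])$. Since $\fg[[t]]$ acts on $Z$,
it kills the cohomology sheaves. As $Z$ is proper, $\on{gr}E$ therefore comes from
a bounded coherent complex over the regular ring
$\on{Sym}(\fg_-\cap t^{-l}\fg[[t]])$. So $\on{gr}E$ is perfect over
$\on{Sym}\fg_-$, and $E$ is perfect.

The right side of \eqref{E:BD} is free of finite rank over $\mathcal U(\fg_-)$.
After enlarging $N$, its generators are represented by cycles in $E$. They define
a map to $E$ whose cone is perfect and vanishes over $\QQ$. Such a cone vanishes
after inverting one integer. The resulting isomorphism is $\widehat\fg$-linear,
because this is true over $\QQ$.
\end{proof}

\subsection{Proof of Theorem \ref{T:hecke}}\label{SS:heckeproof}
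Let $O$ be a chart. We first work at points $y\in X\setminus b$. For a bundle on
$X$, let $\mathfrak a$ be the Lie algebra of sections of its adjoint bundle outside
$b\cup y$, and put $\VV_b=\bigotimes\VV^{\lambda_j}_{x_j}$. The Chevalley
complexes $C_\bullet(\mathfrak a,\VV_b\otimes\VV_y)$ form a resolution of $M$, since
the associated graded complex computes functions on the derived cotangent stack,
which is classical.

Along a fiber of $q_2$ the algebra $\mathfrak a$ does not change, and only $\VV_y$
varies. So the complex of $\cO$-modules underlying $\bH_Z(M)$ is
$C_\bullet(\mathfrak a,\VV_b\otimes E_y)$. Lemma \ref{L:local} now gives an
isomorphism of cohomology sheaves
\begin{equation}\label{E:global}
H^*(\bH_Z(M))\simeq M\otimes(\mathcal V\oplus U)\qquad\text{for }y\notin b .
\end{equation}
Over $K$ this is the isomorphism of \cite[\S5.5]{BD} and \cite{GLC2}, which
respects the connections and the action of $\cO_O$. By flatness it respects them
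over $W$.

By Theorem \ref{T:glc} there is an isomorphism
$\iota:\bH(M)_K\simeq(M\otimes\mathcal V)_K$ on all of $X$, compatible with the
maps $\gamma$. By \eqref{E:split} and \eqref{E:global}, for $y\notin b$ the
cohomology sheaves of $\bH(M)$ are locally direct summands of finite sums of
copies of $M\boxtimes\cO_X$. Hence $\bH(M)$ is concentrated in degree $0$, is flat
over $W$, and has property \eqref{E:lattice}.

The same is true near the points of the special fiber with $y\in b$. Indeed, by
Theorem \ref{T:atlas} the same local system occurs in a chart in which $y$ is not
a singular point. By \S\ref{SS:descent} the two modules $M$ become isomorphic after
a smooth base change.

Now assume that $O_k$ is irreducible, and let $\xi$ be the generic point of
$O_k\times S_k\times X_k$. Over the corresponding generic point of $O_K$, the
connection $M$ is absolutely irreducible along $S$, because its reduction is. The
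connection $\mathcal V$ is absolutely irreducible and non-trivial, because the
monodromy is dense. By Schur's lemma, at $\xi$ the isomorphism \eqref{E:global}
respects the splitting \eqref{E:split}. Moreover, its first component differs from
$\iota$ by a rational function on $O_K$. This function is $p^a$ times a unit at
the generic point of $O_k$, for some $a\in\QQ$.

So $p^a\iota$ is an isomorphism of lattices at $\xi$. By \eqref{E:lattice} it is an
isomorphism of lattices along the whole special fiber. As in \S\ref{SS:descent},
these isomorphisms commute with the descent datum up to a power of $p$, which must
be trivial. Their reductions descend to $\Loc$. \qed

\subsection{Hecke eigen-objects}
For $\sigma\in\Loc(k)$, let $\Aut_\sigma$ be the derived fiber of $\cP$. Theorem
\ref{T:hecke} gives
\begin{equation}\label{E:eigen}
\bH(\Aut_\sigma)\simeq\Aut_\sigma\boxtimes V_\sigma .
\end{equation}
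The support of $H^0(\Aut_\sigma)$ is the whole Hitchin fiber over $c(\sigma)$, so
$\Aut_\sigma\ne0$. Being maximal Cohen--Macaulay on a flat family, $\cP$ is flat
over the smooth locus of $\Loc$. Thus $\Aut_\sigma$ is a single coherent
$\cD$-module whenever $\sigma$ has no infinitesimal automorphisms.

\section{The equivalence for irreducible local systems}\label{S:equiv}

By Lemma \ref{L:irr}, $\Loc\el$ is the stack of irreducible local systems. Let
$D^b(\cD\el_{\Bun})$ be the bounded derived category of coherent twisted sheaves on
$\Higgs\el$.

\begin{thm}\label{T:equiv}
The functor $\Phi:D^b(\on{Coh}\Loc\el)\to D^b(\cD\el_{\Bun})$ with kernel $\cP$ is
an equivalence. It is linear over $A\el$ and satisfies
$\bH(\Phi(\cF))\simeq\Phi(\cF\otimes\mathcal V)$.
\end{thm}

The last formula follows from Theorem \ref{T:hecke} and the projection formula.
For the rest we need two lemmas.

\begin{lem}\label{L:orth}
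Let $\sigma\in\Loc\el(k)$.
\begin{enumerate}
\item $\Ext^*(\Aut_\sigma,\Aut_{\sigma'})=0$ for all but finitely many
$\sigma'\in\Loc\el(k)$.
\item The Kodaira--Spencer map $T_\sigma\Loc\to\Ext^1(\Aut_\sigma,\Aut_\sigma)$ is
injective.
\end{enumerate}
\end{lem}

\begin{proof}
(1) Let $e$ be the total dimension of the $\Ext$ groups; it is finite by Theorem
\ref{T:known}(3). Combine the self-adjointness of $\bH_Z$ with \eqref{E:split} and
\eqref{E:eigen}, and take the sum of all cohomology sheaves. This gives an
isomorphism of bundles with connection
$$
(V_\sigma^*\oplus\cO_X^{\dim U})^{\oplus e}\simeq
(V_{\sigma'}\oplus\cO_X^{\dim U})^{\oplus e}.
$$
If $e\ne0$, then $V_\sigma\simeq V_{\sigma'}$ by the Krull--Schmidt theorem and the
self-duality of $V$.

The pairs consisting of $\sigma'\in\Loc\el$ and such an isomorphism form a scheme
of finite type. The smooth group of horizontal automorphisms of $V_\sigma$ acts on
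it. Its tangent spaces are $H^0_{dR}(X,(\End V/\cg)_{\sigma'})$, and the Lie algebra
$H^0_{dR}(X,\End V_{\sigma'})$ surjects onto them because $\cg$ is a direct summand.
So all orbits are open, and there are finitely many of them.

(2) Suppose that a first order deformation of $\sigma$ induces the trivial
deformation of $\Aut_\sigma$. By Theorem \ref{T:hecke} it induces the trivial
deformation of $\Aut_\sigma\boxtimes V_\sigma$, and hence of $V_\sigma$. But
$H^1_{dR}(X,\cg_\sigma)$ is a direct summand of $H^1_{dR}(X,\End V_\sigma)$.
\end{proof}

Shrink $A^0$ so that none of its points is fixed by a non-trivial diagram
automorphism. Over $A^0$ the fiber product $\Loc\times_A\Higgs$ is smooth, so $\cP$
is invertible there.

\begin{lem}\label{L:inj}
If $c(\sigma)\in A^0$ and $\Aut_\sigma\simeq\Aut_{\sigma'}$, then
$\sigma\simeq\sigma'$.
\end{lem}

\begin{proof}
Clearly $c(\sigma)=c(\sigma')$. The module $\Aut_\sigma$ is invertible on a smooth
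connected Hitchin fiber. So its endomorphisms are scalars and
$\dim\Ext^1(\Aut_\sigma,\Aut_\sigma)\le2d$. Thus the Kodaira--Spencer maps at
$\sigma$ and $\sigma'$ are bijective.

Choose points of charts above $\sigma$ and $\sigma'$; the charts are smooth over $W$
at these points. Lift the first one to a $W$-point $o$ whose local system
$\tilde\sigma$ has Zariski dense monodromy over $K$. This is possible by Baire's
theorem. Flat liftings of a module from $W/p^l$ to $W/p^{l+1}$ differ by classes in
$\Ext^1$. So we can lift the second point, step by step, to a $W$-point $o'$ with
compatible isomorphisms $M_o/p^l\simeq M_{o'}/p^l$. Let $\tilde\sigma'$ be its local
system.

The isomorphisms of \S\ref{SS:heckeproof} on our two charts are defined over a finite
extension $W'$ of $W$. Apply $\bH$ and then $\Hom(M_o/p^l,-)$ along $\Bun$. We obtain
compatible horizontal isomorphisms $V_{\tilde\sigma}\simeq V_{\tilde\sigma'}$ over
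$W'/p^l$. By Grothendieck's existence theorem they come from an isomorphism over
$W'$.

This isomorphism identifies the subbundles $\cg_{\tilde\sigma}$ and
$\cg_{\tilde\sigma'}$ of $\End V_{\tilde\sigma}$. Indeed, over $K$ the first is the
Lie algebra of the monodromy group, so it is contained in the second. Reducing to
$k$, we get a horizontal isomorphism of bundles of Lie algebras
$\cg_\sigma\simeq\cg_{\sigma'}$. Thus $\sigma'$ is the twist of $\sigma$ by a diagram
automorphism. This automorphism fixes $c(\sigma)$, so it is trivial.
\end{proof}

\subsection{Proof of Theorem \ref{T:equiv}: full faithfulness}
By Theorem \ref{T:known}(3), $\cP$ is a perfect complex on $\Loc\el\times\Higgs\el$
whose support is proper over both factors. So $\Phi$ has a left adjoint $\Phi^L$ and
a right adjoint. Let $\cQ$ be the kernel of $\Phi^L\Phi$ on $\Loc\el\times\Loc\el$.
We must show that the counit $\varepsilon:\cQ\to\Delta_*\cO$ is an isomorphism.

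The derived fiber of $\cQ$ at $(\sigma,\sigma')$ is dual to
$\on{RHom}(\Aut_\sigma,\Aut_{\sigma'})$. By Serre duality it lies in degrees
$[-2d,0]$. By Lemma \ref{L:orth}(1), the support of $\cQ$ is quasi-finite over the
first factor, so it has codimension at least $2d$. The acyclicity lemma shows that
$\cQ$ is a Cohen--Macaulay sheaf of dimension $2d$, placed in degree $0$. In
particular it is flat over the first factor. A pair $(\sigma,\sigma')$ lies in its
support if and only if $\Hom(\Aut_\sigma,\Aut_{\sigma'})\ne0$, and by Serre duality
the support is symmetric.

Suppose that $c(\sigma)\in A^0$ and that $(\sigma,\sigma')$ lies in the support. Then
there are non-zero maps in both directions between the invertible sheaves
$\Aut_\sigma$ and $\Aut_{\sigma'}$. So they are isomorphic, and $\sigma'=\sigma$ by
Lemma \ref{L:inj}. Thus $\Phi^L\Phi(k_\sigma)$ is a sheaf supported at $\sigma$. Its
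map to $k_\sigma$ induces a bijection on $\Hom(-,k_\sigma)$ and, by Lemma
\ref{L:orth}(2), an injection on $\Ext^1(-,k_\sigma)$. So this map is surjective, and
its kernel has no non-zero map to $k_\sigma$. Hence $\varepsilon$ is an isomorphism
over $A^0$. By flatness it is injective everywhere.

If $\sigma$ has no automorphisms, then $\varepsilon$ is surjective at
$(\sigma,\sigma)$, since the identity of $\Aut_\sigma$ is non-zero. The points with
non-trivial automorphisms have codimension at least $2$ in $\Loc\el$. Indeed, the
generic stabilizer is trivial, and an automorphism of order prime to $p$ has a
symplectic fixed locus. So the cokernel of $\varepsilon$ has dimension at most $2d-2$.
But it is the cokernel of an injection of Cohen--Macaulay sheaves of dimension $2d$,
so it has depth at least $2d-1$ at any closed point of its support. It is therefore
zero.

\subsection{Proof of Theorem \ref{T:equiv}: essential surjectivity}
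The canonical bundle of $\Higgs\el$ is trivial. By Serre duality over $A\el$, the left
and right orthogonals of the image of $\Phi$ coincide. So every object is the direct
sum of an object of the image and an object $\cF$ orthogonal to the image.

We claim that such an $\cF$ vanishes over $A^0$. Let $a\in A^0$. By Lemma
\ref{L:inj}, each component of $c^{-1}(a)$ maps injectively, hence surjectively, to a
component of the Picard scheme of invertible twisted sheaves on $\chi^{-1}(a)$. By
Mukai's theorem, the corresponding $\Aut_\sigma$ detect every non-zero object on
$\chi^{-1}(a)$ with the same character of $Z(G)$. Different components give orthogonal
sheaves, and hence different characters. There are $|Z(G)|$ components, so every
character occurs. This proves the claim.

A torsion-free sheaf has no non-zero direct summand that vanishes over $A^0$. So all
torsion-free coherent twisted sheaves lie in the image of $\Phi$. Every coherent
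twisted sheaf is a quotient of a torsion-free one: it embeds in the direct image of
its pull-back to an affine \'etale cover, and on that cover it is a quotient of a
locally free sheaf. Hence $\Phi$ is essentially surjective. \qed

\subsection{Eigen-objects with nilpotent $p$-curvature}\label{SS:nonunique}
Let $Y\subset\Higgs$ be the zero section. Since $q_1$ and $q_2$ are smooth, in the
cotangent correspondence that computes $\bH_Z$ one Higgs field vanishes if and only if
the other does. So $\bH_Z$, and with it $\bH$, commutes with the local cohomology
functor $R\Gamma_Y$.

Now let $c(\sigma)=0$. The support of $\Aut_\sigma$ is the global nilpotent cone, which
contains $Y$ properly. So $R\Gamma_Y\Aut_\sigma$ and the cone of
$R\Gamma_Y\Aut_\sigma\to\Aut_\sigma$ are both non-zero. Both satisfy \eqref{E:eigen},
and there are no non-zero morphisms of any degree from the first to the second. This
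happens even when $\sigma$ is a smooth point of $\Loc$ without automorphisms. Thus over
the nilpotent cone an eigen-object is not determined by its eigenvalue.

\end{document}
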